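# Sobolev regularity on BD up to the sharp ellipticity threshold, without boundedness

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every minimiser of a $\mu$-elliptic linear growth functional of the symmetric gradient belongs to $W^{1,1}_{\rm loc}$ if $\mu\le3$, and to $W^{1,p}_{\rm loc}$ for some $p>1$ if $\mu<3$. This holds in every dimension, with no boundedness or structure assumption. The previous unconditional range was $\mu<1+2/n$. We prove the same result for vectorial problems on BV. For every $\mu>3$ and $n\ge2$ we construct a BD-minimiser with an interior jump.

## 1. Introduction

Let $n\ge2$, let $\mathbb S$ be the space of symmetric $n\times n$ matrices, and put $\langle z\rangle=\sqrt{1+|z|^2}$. We consider integrands $f\in C^2(\mathbb S)$ satisfying
$$c_0|z|-c_2\le f(z)\le c_1(1+|z|),\tag{1.1}$$
$$\lambda\langle z\rangle^{-\mu}|\xi|^2\le f''(z)[\xi,\xi]\le\Lambda\langle z\rangle^{-1}|\xi|^2,\tag{1.2}$$
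with positive constants and $\mu>1$. Then $|f'|\le c_1$. The area integrand $\langle z\rangle$ has $\mu=3$.

For $u\in BD_{\rm loc}(\Omega)$, decompose the symmetric gradient as $Eu=\mathcal Eu\,dx+E^su$. If $E^su=0$, we write $u\in LD_{\rm loc}$ and $\varepsilon(u)=\mathcal Eu$. With $f^\infty(z)=\lim_{t\to\infty}f(tz)/t$, define the measure
$$f(Eu)=f(\mathcal Eu)\,dx+f^\infty\Big(\frac{dE^su}{d|E^su|}\Big)|E^su| .$$
We call $u$ a *local minimiser* if $f(Eu)(K)\le f(Ev)(K)$ whenever $K\subset\Omega$ is compact and $v\in BD_{\rm loc}(\Omega)$ equals $u$ outside $K$.

On a bounded Lipschitz domain with outer normal $\mathbf n$, a *generalised minimiser* with datum $u_0\in LD(\Omega)$ is a minimiser over $BD(\Omega)$ of
$$f(Ev)(\Omega)+\int_{\partial\Omega}f^\infty((u_0-v)\odot\mathbf n)\,d\mathcal H^{n-1}.\tag{1.3}$$
Generalised minimisers are local minimisers.

### Previous results

* Gmeineder and Kristensen [GK] proved that all generalised minimisers belong to $LD\cap W^{1,p}_{\rm loc}$, for some $p>1$, if $\mu<1+1/n$. Under a BMO hypothesis on an approximating sequence, they treated one minimiser for $\mu<1+3/(2n)$.
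* Gmeineder [G1] extended the unconditional range to $\mu<1+2/n$. To my knowledge this is the best unconditional result on BD.
* Beck, Eitler and Gmeineder [BEG] reached $\mu\le3$ for minimisers that are **assumed to be locally bounded**. For these they obtain $Du\in L\log L_{\rm loc}$.
* The same two ranges are known for full gradients, by work of Bildhauer [B] and Beck and Schmidt [BS]. Beck, Gmeineder and Schäffner [BGS] added the unconditional case $n=\mu=2$. They leave open even the range $\mu<1+2/(n-1)$ for general vectorial integrands.
* Gmeineder [G2] constructed, for every $\mu>3$, a scalar BV-minimiser in the plane with a jump.

### New results

**Theorem A.** *Assume (1.1) and (1.2) with $1<\mu\le3$, and let $u\in BD_{\rm loc}(\Omega)$ be any local minimiser. For concentric balls $B_r\subset B_{2r}\Subset\Omega$ put $\mathcal M=1+r^{-n}|Eu|(B_{2r})$.*

1. *We have $u\in W^{1,1}_{\rm loc}(\Omega;\mathbb R^n)$ and*
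$$\inf_{W^T=-W}\ r^{-n}\int_{B_r}|Du-W|\le C\mathcal M\log(1+\mathcal M).$$
2. *If $\mu<3$, then $u\in W^{1,p}_{\rm loc}$ for $p=1+\kappa(3-\mu)$, where $\kappa=\kappa(n,c_1/c_0)>0$, and*
$$\inf_{W^T=-W}\ r^{-n}\int_{B_r}|Du-W|^p\le C\mathcal M^2.$$

*The constant $C$ depends only on $n$ and the parameters in (1.1)–(1.2). All generalised minimisers belong to $LD(\Omega)$, and on a connected domain they are unique up to a rigid motion.*

**Theorem B.** *Let $f\in C^2(\mathbb R^{N\times n})$ satisfy (1.1) and (1.2) with $1<\mu\le3$. Every local minimiser $u\in BV_{\rm loc}(\Omega;\mathbb R^N)$ of $f(Du)$ belongs to $W^{1,1}_{\rm loc}$. If $\mu<3$, it belongs to $W^{1,p}_{\rm loc}$ for some $p>1$.*

The range in Theorem B is sharp by [G2]. The following symmetric gradient counterpart of [G2] shows that the range in Theorem A(1) is sharp in every dimension.

**Theorem C.** *For every $n\ge2$ and $\mu>3$ there is $f\in C^\infty(\mathbb S)$ satisfying (1.1)–(1.2) that has a bounded generalised minimiser on a cube with a jump across an interior hyperplane.*

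The exponent $p$ is not optimised, and we do not decide whether some $p>1$ works at $\mu=3$.

The endpoint $\mu=3$ requires a substitute for Korn's inequality, which fails in $L^1$. Parametrise oriented lines $\ell$ by $\xi\in S^{n-1}$ and $y\in\xi^\perp$. Put $d\ell=dy\,d\xi$, where $d\xi$ is normalised surface measure. For $w\ge0$ define
$$Xw(\ell)=\int_\ell w\,d\mathcal H^1,\qquad \mathcal N(w)=\int Xw\,\log_+(Xw)\,d\ell .$$

**Theorem D.** *Every $u\in W^{2,1}(B_3;\mathbb R^n)$ satisfies, with $\varepsilon=\varepsilon(u)$,*
$$\int_{B_1}|Du|\le C_n\int_{B_2}\Big(|u|+\langle\varepsilon\rangle+\frac{|\nabla\varepsilon|}{\langle\varepsilon\rangle}\Big)+C_n\,\mathcal N(|\varepsilon|1_{B_3}).$$

### Method

Earlier proofs for $\mu\le3$ test the Euler equation with $u$ times a function of its gradient. This is where they need $u\in L^\infty$. We proceed in three different steps.

First, the usual second order estimate gives $\log\langle\mathcal Eu\rangle\in BV_{\rm loc}$. This function is therefore finite $\mathcal H^{n-1}$-a.e., which excludes a singular part (§3). Second, Caccioppoli's inequality quantitatively prevents $|Eu|$ from concentrating on sets that are small in dimension $n-1$ (§4). This settles $\mu<3$ and bounds $\mathcal N$ for $\mu=3$. Third, Theorem D (§5) gives the full gradient at the endpoint (§6).

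Several ingredients are classical. The integration by parts in Lemma 3.1 goes back to Seregin (see [FS, G1]). Proposition 3.3 uses a case of Anzellotti's Euler equation [An]. Lemma 4.1 is a simplex argument of the kind used in [ACD, CCF]. Proposition 4.3 combines a Gehring-type stopping time with Widman's hole filling.

## 2. Standard facts

Let $\mathcal R$ be the space of rigid motions $x\mapsto Wx+b$ with $W^T=-W$. On a ball $B$, let $\Pi$ be the $L^2(B)$-orthogonal projection onto $\mathcal R$; it extends to $L^1(B)$. Let $\phi_\rho$ be a standard radial mollifier. We use the following results.

**(F1)** [TS, ACD, FS] The embedding $BD(B)\subset L^1(B)$ is compact, and $\|u-\Pi u\|_{L^{n/(n-1)}(B)}\le C_n|Eu|(B)$. For $1<p<\infty$, Korn's inequality $\|u-\Pi u\|_{W^{1,p}(B)}\le C_{p,B}\|\varepsilon(u)\|_{L^p(B)}$ holds. The measure $|Eu|$ vanishes on $\mathcal H^{n-1}$-null sets.

**(F2)** [GS, DT] On bounded open sets $U$, the functional $f(Eu)(U)$ is lower semicontinuous along bounded sequences in $BD(U)$ that converge in $L^1$. Jensen's inequality $f(\varepsilon(u*\phi_\rho))\le f(Eu)*\phi_\rho$ holds.

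**(F3)** [AFP, Cor. 3.80] If $h\in BV_{\rm loc}$, then $h*\phi_\rho$ has a finite limit $\mathcal H^{n-1}$-a.e. as $\rho\to0$.

**(F4)** [MZ] If a measure $\omega\ge0$ satisfies $\omega(B_r(x))\le Kr^{n-1}$ for all balls, then $\int|h|\,d\omega\le C_nK\int|\nabla h|$ for $h\in C_c^\infty(\mathbb R^n)$. If $\omega\ll dx$, mollification and Fatou's lemma extend this to compactly supported $h\in BV$.

**(F5)** [Al] If $u\in BV$, then $dD^su/d|D^su|$ has rank one $|D^su|$-a.e.

We also use two elementary facts. The identity $\partial_j\partial_ku_i=\partial_j\varepsilon_{ik}+\partial_k\varepsilon_{ij}-\partial_i\varepsilon_{jk}$ gives
$$|D^2u|\le3|\nabla\varepsilon(u)|.\tag{2.1}$$
If $a$ is affine and $Z\subset B_r$ has $|Z|\ge\theta|B_r|$, then
$$\sup_{B_r}|a|+r|Da|\le\frac{C(n,\theta)}{|Z|}\int_Z|a|.\tag{2.2}$$
Indeed, a slab of width $c(n,\theta)r$ contains at most half of $Z$.

Local minimality is preserved by the rescaling $u\mapsto u(x_0+r\,\cdot)/r$. **In §§3–4**, $u$ is a local minimiser, $1<\mu\le3$, $\overline B_6\subset\Omega$, and
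$$M=1+|Eu|(B_6),\qquad \nu=\langle\mathcal Eu\rangle,\qquad\sigma=f'(\mathcal Eu).$$
Smooth variations give $\operatorname{div}\sigma=0$.

## 3. Absence of the singular part

**Lemma 3.1.** *There are $\varepsilon_j\in W^{1,2}(B_4;\mathbb S)$ with $\varepsilon_j\to\mathcal Eu$ a.e. and*
$$\int_{B_4}\Big(\langle\varepsilon_j\rangle+\sum_kf''(\varepsilon_j)[\partial_k\varepsilon_j,\partial_k\varepsilon_j]\Big)\le CM.$$

*Proof.* Put $w_j=u*\phi_{1/j}$. Choose $\alpha_j\downarrow0$ with $\alpha_j\int_{B_5}|\varepsilon(w_j)|^2\to0$, and put $f_j=f+\frac{\alpha_j}2|\cdot|^2$. Let $u_j$ minimise $\int_{B_5}f_j(\varepsilon(v))$ on $w_j+W_0^{1,2}(B_5)$. Extend it by $w_j$, and set $\varepsilon_j=\varepsilon(u_j)$.

Take $\zeta\in C_c^\infty(B_6;[0,1])$ with $\zeta=1$ on $B_5$. Minimality of $u_j$ and (F2) give
$$\int\zeta f(\varepsilon_j)+\frac{\alpha_j}2\int_{B_5}|\varepsilon_j|^2\le\int\zeta\,df(Eu)+o(1).\tag{3.1}$$
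In particular, $\int_{B_5}\langle\varepsilon_j\rangle\le CM$ for large $j$.

Let $\Delta(z,z')=\frac12f(z)+\frac12f(z')-f(\frac{z+z'}2)\ge0$. Comparing $u$ with $u+\frac\zeta2(u_j-u)$ and using convexity, we get
$$\int_{B_5}\Delta(\varepsilon_j,\mathcal Eu)\le\frac12\int\zeta f(\varepsilon_j)-\frac12\int\zeta\,df(Eu)+c_1\int|\nabla\zeta||w_j-u|.$$
Together with (3.1), this yields
$$\int_{B_5}\Delta(\varepsilon_j,\mathcal Eu)+\alpha_j\int_{B_5}|\varepsilon_j|^2\to0.$$
By strict convexity, $\Delta(\cdot,z')$ is strictly increasing along rays from $z'$. Hence a subsequence of $\varepsilon_j$ converges to $\mathcal Eu$ a.e. in $B_5$.

Since $f_j''$ is bounded and uniformly positive, difference quotients and Korn's inequality give $u_j\in W^{2,2}_{\rm loc}(B_5)$. Fix $j$ and write, with summation over repeated indices,
$$e=\varepsilon_j,\qquad v=u_j-\Pi u_j,\qquad\tau=f_j'(e),\qquad A=\partial_k\tau:\partial_ke .$$
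The field $\tau$ is symmetric and divergence free. For $\psi\in C_c^\infty(B_5)$, the relation $\partial_kv_l=2e_{lk}-\partial_lv_k$ gives
$$\begin{aligned}\int\psi A&=-\int\partial_k\tau_{lm}\,\partial_m\psi\,\partial_kv_l\\&=-2\int\partial_k\tau_{lm}\,\partial_m\psi\,e_{lk}+\int\tau_{lm}\big(\partial_{klm}\psi\,v_k+\partial_{lm}\psi\operatorname{tr}e\big).\end{aligned}\tag{3.2}$$
We have $|\nabla\tau|^2\le(\Lambda\langle e\rangle^{-1}+\alpha_j)A$ and $|\tau|\le c_1+\alpha_j|e|$. Take $\psi=\varphi^2$, with a cut-off $\varphi$ equal to $1$ on $B_4$. Young's inequality and (F1) give
$$\int\varphi^2A\le C\int_{B_5}(|e|+\alpha_j|e|^2)\le CM$$
for large $j$. ∎

Put $\mu_0=1+\frac1{2n}$.

**Corollary 3.2.**

(a) *The functions $\log\nu$ and $\nu^{(3-\mu)/2}$ have $BV(B_4)$-norm at most $CM$.*

(b) *Suppose that also $f''(z)\ge\lambda'\langle z\rangle^{-\mu_0}$ for some $\lambda'>0$. Then $\mathcal Eu\in W^{1,q}(B_4)$ for some $q>1$, and $\int_{B_4}|\nabla\mathcal Eu|/\nu\le CM$ with $C$ independent of $\lambda'$.*

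*Proof.* By $\mu\le3$, Cauchy–Schwarz and Lemma 3.1,
$$\int_{B_4}\frac{|\nabla\varepsilon_j|}{\langle\varepsilon_j\rangle}\le\int_{B_4}\langle\varepsilon_j\rangle^{\frac{1-\mu}2}|\nabla\varepsilon_j|\le\Big(\int_{B_4}\frac{|\nabla\varepsilon_j|^2}{\langle\varepsilon_j\rangle^\mu}\Big)^{\frac12}\Big(\int_{B_4}\langle\varepsilon_j\rangle\Big)^{\frac12}\le CM.\tag{3.3}$$
So $\log\langle\varepsilon_j\rangle$ and $\langle\varepsilon_j\rangle^{(3-\mu)/2}$ are bounded by $CM$ in $W^{1,1}(B_4)$. Compactness in $BV$ and a.e. convergence give (a).

In (b), $\langle\varepsilon_j\rangle^{-\mu_0/2}\nabla\varepsilon_j$ is bounded in $L^2$. Hence $\langle\varepsilon_j\rangle^{1-\mu_0/2}$ is bounded in $W^{1,2}\subset L^{2n/(n-1)}$. Thus $\langle\varepsilon_j\rangle$ is bounded in $L^s$ with $s=1+\frac1{2n-2}>\mu_0$. By Hölder's inequality, $\varepsilon_j$ is bounded in $W^{1,q}$ with $q=2s/(s+\mu_0)>1$. Therefore $\nabla\varepsilon_j/\langle\varepsilon_j\rangle\rightharpoonup\nabla\mathcal Eu/\nu$ in $L^q$, and (3.3) passes to the limit. ∎

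**Proposition 3.3.** *$E^su=0$ in $\Omega$.*

*Proof.* Let $P=dE^su/d|E^su|$ and $0\le\varphi\in C_c^\infty(\Omega)$. Differentiating the energy of $(1+t\varphi)u$ at $t=0$ gives
$$\int\sigma:(\varphi\,\mathcal Eu+u\odot\nabla\varphi)+\int\varphi f^\infty(P)\,d|E^su|=0.$$
The field $\sigma_\rho=\sigma*\phi_\rho$ is smooth and divergence free near $\operatorname{supp}\varphi$, so
$$\int\sigma_\rho:(\varphi\,\mathcal Eu+u\odot\nabla\varphi)+\int\varphi\,\sigma_\rho:P\,d|E^su|=0.$$
Subtracting and using dominated convergence, we find
$$\lim_{\rho\to0}\int\varphi\,\big(f^\infty(P)-\sigma_\rho:P\big)\,d|E^su|=0.\tag{3.4}$$

For $z,Q\in\mathbb S$ with $|Q|=1$ we have $f^\infty(Q)=\lim_{t\to\infty}f'(z+tQ):Q$. Therefore
$$f^\infty(Q)-f'(z):Q=\int_0^\infty f''(z+tQ)[Q,Q]\,dt\ge\frac\lambda{\mu-1}\langle z\rangle^{1-\mu}.$$
Take $Q=P(x)$ and $z=\mathcal Eu(y)$, and average in $y$ against $\phi_\rho(x-y)$. Jensen's inequality gives
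$$f^\infty(P(x))-\sigma_\rho(x):P(x)\ge\frac\lambda{\mu-1}\exp\Big((1-\mu)\big((\log\nu)*\phi_\rho\big)(x)\Big).$$
By Corollary 3.2(a) and scaling, $\log\nu\in BV_{\rm loc}(\Omega)$. By (F3) and (F1), the right side has a strictly positive limit $|E^su|$-a.e. Fatou's lemma and (3.4) now give $|E^su|(\{\varphi>0\})=0$. ∎

## 4. Non-concentration

For $v\in LD(B)$ and almost every pair $(x,y)\in B\times B$,
$$|(v(x)-v(y))\cdot(x-y)|\le|x-y|\int_{[x,y]}|\varepsilon(v)|\,d\mathcal H^1.\tag{4.1}$$
For smooth $v$ this holds for all pairs by the fundamental theorem of calculus. The general case follows by mollification and the Fubini bound
$$\int_B\int_B\int_{[x,y]}|h|\,d\mathcal H^1dx\,dy\le C_B\int_B|h|.\tag{4.2}$$

**Lemma 4.1.** *Let $B$ be a ball, $v:B\to\mathbb R^n$ a Borel map, and $t,\eta>0$. Suppose that $|(v(x)-v(y))\cdot(x-y)|\le t|x-y|$ outside a set of pairs of measure at most $\eta|B|^2$. Then some $a\in\mathcal R$ satisfies $|\{|v-a|>C_nt\}|\le C_n\eta|B|$.*

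*Proof.* We may assume that $B=B_1$ and that $\eta$ is small. Call a pair good if it satisfies the inequality. Fix small balls $U_0,\dots,U_n\subset B$ such that all simplices with vertices $x_i\in U_i$ are uniformly nondegenerate. By Chebyshev's inequality we can choose $x_i\in U_i$ with two properties. All pairs $(x_i,x_j)$ are good. Also, all pairs $(x_i,z)$ are good for $z$ outside a set of measure $C\eta$.

Let $x\mapsto v(x_0)+L(x-x_0)$ interpolate $v$ at the vertices. Then $|L(x_i-x_j)\cdot(x_i-x_j)|\le Ct$, and polarisation gives $|L^{\rm sym}|\le Ct$. Hence $a(x)=v(x_0)+L^{\rm skew}(x-x_0)$ satisfies $|(v-a)(x_i)|\le Ct$.

For nonexceptional $z$ it follows that $|(v-a)(z)\cdot(z-x_i)|\le Ct$ for all $i$. Subtracting gives $|(v-a)(z)\cdot(x_i-x_0)|\le Ct$ for all $i$, and so $|(v-a)(z)|\le Ct$. ∎

Write $\mathcal H_\infty^{n-1}(\Gamma)=\inf\{\sum r_i^{n-1}:\Gamma\subset\bigcup B_{r_i}(x_i)\}$.

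**Lemma 4.2.** *Let $B$ have radius $r$, let $v\in LD(B)$, let $\Gamma\subset B$ be Borel, and let $0<\eta\le1$. Suppose that*
$$\int_B|\varepsilon(v)|\le m,\qquad\int_{B\setminus\Gamma}|\varepsilon(v)|\le\eta m,\qquad\mathcal H^{n-1}_\infty(\Gamma)\le\eta r^{n-1}.$$
*Then $\inf_{a\in\mathcal R}\int_B|v-a|\le C_n\eta^{1/(2n)}rm$.*

*Proof.* Normalise $r=m=1$. By (F1) we may assume that $\eta$ is small. The pairs whose segment meets a given ball of radius $\rho$ have measure at most $C\rho^{n-1}$, as one sees by fixing $y-x$. So the pairs whose segment meets $\Gamma$ have measure at most $C\eta$. By (4.2), the pairs with $\int_{[x,y]\setminus\Gamma}|\varepsilon(v)|>\sqrt\eta$ have measure at most $C\sqrt\eta$.

By (4.1) and Lemma 4.1, some $a\in\mathcal R$ satisfies $|v-a|\le C\sqrt\eta$ outside a set $Z$ with $|Z|\le C\sqrt\eta$. Apply (2.2) to $a-\Pi v$ on $B\setminus Z$. With (F1), this gives $\|v-a\|_{L^{n/(n-1)}(B)}\le C$. Hence $\int_Z|v-a|\le C|Z|^{1/n}$. ∎

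Define
$$\omega=\nu1_{B_4}\,dx,\qquad\Theta(x)=\sup_{r>0}r^{1-n}\omega(B_r(x)).$$

**Proposition 4.3.** *There is $\delta=\delta(n,c_1/c_0)\in(0,1]$ such that*
$$\omega(B_3\cap\{\Theta>tM\})\le CMt^{-\delta}\qquad(t\ge1).$$

*Proof.* By Proposition 3.3 we may test $\operatorname{div}\sigma=0$ with a cut-off times $u-a$, where $a\in\mathcal R$. Since $\sigma:\varepsilon(u)\ge f(\varepsilon(u))-f(0)$, every ball $B$ of radius $r$ with $2B\subset B_4$ satisfies
$$\omega(B)\le\frac{2c_1}{c_0r}\inf_{a\in\mathcal R}\int_{2B}|u-a|+Cr^n.\tag{4.3}$$

Put $T_R(s)=\omega(B_R\cap\{\Theta>s\})$. Let $3\le R<R'\le4$ and $s\ge C_*M(R'-R)^{1-n}$, where $C_*$ is large. For $x\in B_R$ with $\Theta(x)>s$, let $r$ be the largest radius with $\omega(B_r(x))=sr^{n-1}$. Set $B=B_r(x)$. Then
$$\omega(B_\rho(x))\le s\rho^{n-1}\qquad(\rho\ge r).\tag{4.4}$$
Since $\omega(\mathbb R^n)\le CM$, a large $C_*$ ensures that $2B\subset B_{R'}$. It also ensures that the last term of (4.3) is at most $\omega(B)/2$. Thus
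$$r\,\omega(B)\le\frac{4c_1}{c_0}\inf_{a\in\mathcal R}\int_{2B}|u-a|.\tag{4.5}$$

Let $0<\eta<1$, $L=15^{n-1}/\eta$, and $\Gamma=2B\cap\{\Theta>Ls\}$. For $y\in2B$ and $\rho\ge r$, (4.4) gives $\omega(B_\rho(y))\le3^{n-1}s\rho^{n-1}$. Hence each $y\in\Gamma$ is the centre of a ball $B_\rho(y)\subset3B$ with $\omega(B_\rho(y))>Ls\rho^{n-1}$. By Vitali's covering lemma,
$$\mathcal H^{n-1}_\infty(\Gamma)\le\frac{5^{n-1}\omega(3B)}{Ls}\le\eta r^{n-1}.$$
Suppose that $\omega(2B\setminus\Gamma)\le\eta\,\omega(B)$. Then Lemma 4.2 applies on $2B$ with $m=2^{n-1}\omega(B)$. For sufficiently small $\eta=\eta(n,c_1/c_0)$, its conclusion contradicts (4.5). Fix such an $\eta$. Since $\Theta\ge3^{1-n}s$ on $2B$, we have shown that
$$\eta\,\omega(B)\le\omega\big(2B\cap\{3^{-n}s<\Theta\le Ls\}\big).$$

Select balls $B^i$ of this kind such that the $2B^i$ are disjoint and the $10B^i$ cover $B_R\cap\{\Theta>s\}$. With $K=10^{n-1}/\eta$, (4.4) gives
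$$T_R(Ls)\le T_R(s)\le K\big(T_{R'}(3^{-n}s)-T_{R'}(Ls)\big).$$
Since $T_{R'}(Ls)\ge T_R(Ls)$, it follows that
$$T_R(Ls)\le\frac K{K+1}\,T_{R'}(3^{-n}s).$$
Put $R_k=3+2^{-k}$ and $s_k=C_*M(3^nL)^k$. The choice $R=R_{k+1}$, $R'=R_k$, $s=3^ns_k$ is admissible. Hence $T_{R_k}(s_k)\le CM(\frac K{K+1})^k$, which proves the claim. ∎

**Corollary 4.4.** *With $p=1+\delta(3-\mu)/8$,*
$$\int_{B_3}\nu^p\le CM^2,\qquad\mathcal N(\nu1_{B_3})\le CM\log(1+M).$$

*Proof.* Let $h$ be either function in Corollary 3.2(a), and let $t\ge1$. The restriction $\omega'$ of $\omega$ to $\{\Theta\le\sqrt tM\}$ satisfies $\omega'(B_r(x))\le2^{n-1}\sqrt tMr^{n-1}$ for all balls. Applying (F4) to a cut-off times $h$ gives $\int_{B_3}h\,d\omega'\le C\sqrt tM^2$. Chebyshev's inequality and Proposition 4.3 then yield
$$\omega(B_3\cap\{h>tM\})\le CMt^{-\delta/2}.\tag{4.6}$$
Thus $\int_{B_3}h^{\delta/4}d\omega\le CM^{1+\delta/4}$. The choice $h=\nu^{(3-\mu)/2}$ proves the first estimate.

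For the second, split $w=\nu1_{B_3}$ as $w_1+w_2$, where
$$w_1=\nu1_G,\qquad G=B_3\cap\{\Theta\le tM,\ \log\nu\le tM\}.$$
By Proposition 4.3 and (4.6), $\int Xw_2\,d\ell=\int w_2\le CMt^{-\delta/2}$.

For $x\in G$ we have $\int w_1(y)|x-y|^{1-n}dy\le C(tM)^2$. Indeed, the ball of radius $e^{-tM}$ about $x$ contributes at most $C$. Each of the remaining $O(tM)$ dyadic annuli contributes at most $CtM$. Polar coordinates now give
$$\int(Xw_1)^2d\ell=C_n\iint\frac{w_1(x)w_1(y)}{|x-y|^{n-1}}\,dx\,dy\le Ct^2M^3.$$

Use $(Xw-s)_+\le(Xw_1)^2/s+Xw_2$ with $s=t^3M^2$, together with $\int Xw\,d\ell\le CM$. We obtain
$$\int(Xw-s)_+\,d\ell\le CM\min\{1,(M^2/s)^{\delta/6}\}\qquad(s\ge1).$$
The claim follows from $m\log_+m\le m+\int_1^\infty(m-s)_+\,ds/s$. ∎

## 5. Proof of Theorem D

In this section all constants depend only on $n$. The functional $\mathcal N$ is monotone, convex and translation invariant. By mollification, it therefore suffices to treat $u\in C^\infty(\overline B_2)$ and to prove the inequality with $\mathcal N(w)$, where $w=|\varepsilon|1_{B_2}$.

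Put $\nu=\langle\varepsilon\rangle$ and define
$$I(y,z)=\int_{[y,z]}w\,d\mathcal H^1,\qquad b_r(y,\xi)=\min\{I(y,y+r\xi),\,I(y,y-r\xi)\},$$
$$\beta(x,r)=\frac1{|B_r|}\int_{B_r(x)}\int_{S^{n-1}}(b_{2r}(y,\xi)-1)_+\,d\xi\,dy.$$
Because of the minimum, a single thin layer of strain does not contribute to $b_r$ at points outside that layer. This makes $\beta$ summable over scales.

### Step 1. Summation over scales

We claim that
$$\sum_{k\ge0}2^k\int_{\mathbb R^n}\beta(x,2^{-k})\,dx\le8\,\mathcal N(w).\tag{5.1}$$

Fix a line $\ell$ with direction $\xi$, and put $m=Xw(\ell)$. For $y\in\ell$ and $s>0$, let $\rho_s(y)=\inf\{r:b_r(y,\xi)>s\}$. If $s\ge m$, then $\rho_s=\infty$.

If $s<m$, cut $\ell$ at no more than $m/s$ points into intervals of $w$-mass at most $s$. On the two unbounded intervals, $\rho_s=\infty$. On a bounded interval $J$ we have $\rho_s\ge|J|/2$, since both segments in the definition of $b_r$ must leave $J$. Hence $\int_\ell\rho_s^{-1}\le2m/s$.

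Also, $\sum_k2^k1_{\{b_{2^{1-k}}>s\}}\le4/\rho_s$. Integrating over $\ell$ and over $s>1$ gives
$$\sum_k2^k\int_\ell(b_{2^{1-k}}-1)_+\le8m\log_+m.$$
Integration over all lines proves (5.1).

### Step 2. Passing to the next larger scale

Put $\gamma=2^{-n-3}$.

**Claim.** *Let $B_r(x)\subset B_2$, and let $P\subset B_{r/2}(x)$ have $|P|\ge\gamma|B_{r/2}|$. There is $a\in\mathcal R$ such that*
$$P'=\{z\in B_r(x):|u(z)-a(z)|\le C(1+\beta(x,r))\}$$
*satisfies $|P'|\ge\gamma|B_r|$ and $|P\cap P'|\ge c|B_r|$.*

The substitution $u\mapsto u(x+r\,\cdot)$, $w\mapsto rw(x+r\,\cdot)$ preserves line integrals. So assume $B_r(x)=B_1$. Put $\bar\beta=1+\beta(x,r)$. The mean of $b_2$ over $B_1\times S^{n-1}$ is at most $\bar\beta$.

*We first find $a$ on a part of $P$.* Let $0<\theta<1/4$ and $t=\bar\beta/\theta$. Call $(y,z)\in B_1\times B_1$ bad if $I(y,z)>t$.

Fix $0<h<2\theta$ and a line $\ell$ with direction $\xi$, identified with $\mathbb R$. Let $Y$ be the set of $y\in\ell$ for which $(y,y+h\xi)$ is bad. If $y,y'\in Y$ and $y+h<z<y'$, then $z\in B_1$ and $b_2(z,\xi)>t$. Therefore
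$$\mathcal H^1(Y)\le h+\mathcal H^1\{z\in\ell\cap B_1:b_2(z,\xi)>t\}.$$
Integrate over the lines meeting $B_1$, use Chebyshev's inequality, and then integrate against $h^{n-1}dh$. This shows that the bad pairs with $|y-z|<2\theta$ have measure at most $C\theta^{n+1}$.

Consider the balls $U=B_\theta(x')$ with $x'\in B_{3/4}$. The integral in $x'$ of $|P\cap U|/|U|$ equals $|P|$. The integral in $x'$ of the proportion of bad pairs in $U\times U$ is at most $C\theta$. Hence one of these balls has $|P\cap U|\ge c|U|$ and a proportion at most $C\theta$ of bad pairs. Here $c$ and $C$ do not depend on $\theta$.

By (4.1) and Lemma 4.1, some $a\in\mathcal R$ satisfies $|u-a|\le Ct$ on $U$ outside a set of measure $C\theta|U|$. Now fix $\theta=\theta(n)$ small. We obtain a set $P_0\subset P$ with
$$|P_0|\ge c,\qquad|u-a|\le C\bar\beta\ \text{ on }P_0.$$

*We then spread this estimate along segments.* Let $t'=2|B_1|\bar\beta/|P_0|\le C\bar\beta$. At least half of the pairs $(y,\xi)\in P_0\times S^{n-1}$ have $b_2(y,\xi)\le t'$. By the symmetry $\xi\mapsto-\xi$, at least a quarter have $I(y,y+2\xi)\le t'$. Since $P_0\subset B_{1/2}$,
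$$|\{(y,z)\in P_0\times B_1:I(y,z)\le t'\}|\ge\tfrac14|P_0||B_{1/2}|=2\gamma|P_0||B_1|.$$
So for all $z$ in a set of measure at least $\gamma|B_1|$, the set $Y_z=\{y\in P_0:I(y,z)\le t'\}$ has measure at least $\gamma|P_0|$.

For such $z$, (4.1) shows that the affine function $y\mapsto(u-a)(z)\cdot(z-y)$ is bounded in modulus by $C\bar\beta$ on $Y_z$. By (2.2), $|(u-a)(z)|\le C\bar\beta$. This proves the claim.

### Step 3. A chain of rigid motions

Put
$$F(x)=\int_{B_2}|u|+\sum_{j\ge0}2^j\beta(x,2^{-j}).$$
Let $x\in B_1$ and $k\ge0$ satisfy $F(x)\le2^k$. We show that there is a set $P$ with
$$P\subset B_{2^{-k}}(x),\qquad|P|\ge\gamma|B_{2^{-k}}|,\qquad\operatorname{diam}u(P)\le C.\tag{5.2}$$

Write $\beta_j=\beta(x,2^{-j})$. Start with $P_{k+1}=B_{2^{-k-1}}(x)$, and apply Step 2 successively for $j=k,k-1,\dots,0$. This produces $a_j\in\mathcal R$ and $P_j\subset B_{2^{-j}}(x)$ with
$$|u-a_j|\le C(1+\beta_j)\text{ on }P_j,\qquad|P_j|\ge\gamma|B_{2^{-j}}|,\qquad|P_j\cap P_{j+1}|\ge c|B_{2^{-j}}|.$$
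By (2.2), for $0\le j<k$,
$$|Da_j-Da_{j+1}|\le C2^j(1+\beta_j+\beta_{j+1}),\qquad|Da_0|\le C\Big(1+\beta_0+\int_{B_2}|u|\Big).$$
Summing gives $|Da_k|\le C(2^k+F(x))\le C2^k$. Also $\beta_k\le1$. Thus $P=P_k$ satisfies (5.2).

### Step 4. Level sets of the gradient

Fix indices $i,j$. Put $s=2^k$ and $r=1/s$. Let $x\in B_1$ satisfy $F(x)\le s$, and let $P\subset B=B_r(x)$ be as in (5.2).

Let $Z$ be the union of the chords of $B$ parallel to $e_j$ that meet $P$ in length at least $cr$. For small $c$ we have $|Z|\ge|P|/2$. By (5.2) and the mean value theorem, each such chord contains a point where $|\partial_ju_i|\le Ks$, with $K=K(n)$.

Let $\chi(t)=\min\{1,(t-1)_+\}$ and define
$$\zeta=\chi\Big(\frac{|\partial_ju_i|}{Ks}\Big)\Big(1-\chi\Big(\frac\nu s\Big)\Big).$$
This Lipschitz function vanishes somewhere on every chord of $Z$. Hence $\int_Z\zeta\le2r\int_B|\nabla\zeta|$. Poincaré's inequality and (2.1) give
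$$\int_B\zeta\le C\int_Z\zeta+Cr\int_B|\nabla\zeta|\le Cs^{-2}\int_{B\cap\{\nu\le2s\}}|\nabla\varepsilon|.$$

Cover $B_1\cap\{F\le s\}$ by such balls with bounded overlap. Since $\zeta=1$ where $|\partial_ju_i|\ge2Ks$ and $\nu\le s$,
$$|B_1\cap\{|\partial_ju_i|\ge2Ks\}|\le|B_1\cap\{F>s\}|+|B_1\cap\{\nu>s\}|+\frac C{s^2}\int_{B_2\cap\{\nu\le2s\}}|\nabla\varepsilon|.$$
Multiply by $s=2^k$ and sum over $k\ge0$. This yields
$$\int_{B_1}|\partial_ju_i|\le C\int_{B_1}(F+\nu)+C\int_{B_2}\frac{|\nabla\varepsilon|}\nu.$$
Together with (5.1), this proves Theorem D. ∎

## 6. Proofs of Theorems A and B

**Proof of Theorem A.** Proposition 3.3 gives $E^su=0$. By strict convexity of $f$ and convexity of (1.3), two generalised minimisers have the same $\mathcal Eu$. On a connected domain they therefore differ by a rigid motion.

Part (2), with $\kappa=\delta/8$, follows from Corollary 4.4, scaling, a covering argument and Korn's inequality.

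For part (1), assume $\overline B_8\subset\Omega$ and put $M=1+|Eu|(B_8)$. It suffices to show that $u\in W^{1,1}(B_1)$ and
$$\int_{B_1}|Du|\le C\int_{B_8}|u|+CM\log(1+M).\tag{6.1}$$
Indeed, one then subtracts $\Pi u$ on $B_{2r}$, covers $B_r$ by boundedly many balls of radius $r/8$ centred in $B_r$, rescales, and uses (F1).

To apply Theorem D we approximate by minimisers in $W^{2,1}$. Put
$$\psi(z)=h(\langle z\rangle),\qquad h(t)=t-t^{2-\mu_0}.$$
The eigenvalues of $\psi''(z)$ lie between $h''(\langle z\rangle)$ and $h'(\langle z\rangle)/\langle z\rangle$. Hence $c\langle z\rangle^{-\mu_0}\le\psi''(z)\le\langle z\rangle^{-1}$, and $0\le\psi(z)\le\langle z\rangle$. The integrands $f^k=f+\psi/k$ therefore satisfy (1.1)–(1.2) uniformly in $k$. Each of them also satisfies the hypothesis of Corollary 3.2(b).

By (F1) and (F2), $f^k(Ev)(B_8)$ has a minimiser $u^k$ in
$$\mathcal C=\{v\in BD(B_8):v=u\text{ a.e. in }B_8\setminus\overline B_7\}.$$
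Comparison with $u$ and Poincaré's inequality give
$$|Eu^k|(B_8)+\|u^k-u\|_{L^1(B_8)}\le CM.$$
Each $u^k$ is a local minimiser in $B_7$. By Proposition 3.3, Corollary 3.2(b) and (2.1), $u^k\in W^{2,1}(B_3)$. Corollaries 3.2(b) and 4.4 bound the right side of Theorem D uniformly in $k$. Thus $\int_{B_1}|Du^k|$ is bounded by the right side of (6.1).

A subsequence converges in $L^1$ to some $v\in\mathcal C$, and $|Dv|(B_1)$ obeys the same bound. By (F2),
$$f(Ev)(B_8)\le\liminf_kf^k(Eu^k)(B_8)\le f(Eu)(B_8).$$
So both $u$ and $v$ minimise the original functional in $\mathcal C$. Strict convexity gives $\mathcal Ev=\mathcal Eu$, and Proposition 3.3 gives $E^sv=0$ in $B_7$. Hence $v-u$ is a rigid motion in $B_7$, with $L^1$-norm at most $CM$.

It follows that $u\in BV(B_1)$, with $|Du|(B_1)$ bounded as in (6.1). Since $E^su=0$, the measure $D^su$ is skew-symmetric. No skew-symmetric matrix has rank one, so (F5) gives $D^su=0$. ∎

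**Proof of Theorem B.** Repeat §§3–4 with full gradients in place of symmetric gradients, and constants in place of rigid motions. The analogues of (F1) and (F2) for BV are standard [AFP]. Symmetry was used in two places.

In (3.2), stop after the first equality. The factor $\partial_kv_l$ is now an entry of $e$, so Young's inequality applies directly.

Inequality (4.1) becomes $|v(x)-v(y)|\le\int_{[x,y]}|Dv|$. Lemma 4.1 becomes the following consequence of Fubini's theorem: if $|v(x)-v(y)|\le t$ outside a proportion $\eta$ of pairs, then $v$ is within $t$ of a constant outside a proportion $\eta$ of points.

Proposition 3.3 now gives $D^su=0$, and Corollary 4.4 gives $Du\in L^p_{\rm loc}$. ∎

## 7. Proof of Theorem C

We construct the convex conjugate of $f$. As in [G2], minimality is verified with a divergence-free field. Let
$$k=\mu-3>0,\qquad\alpha=\frac{\mu-2}{\mu-1}\in(\tfrac12,1).$$
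Then $k(1-\alpha)=2\alpha-1$ and $(2-\alpha)/(1-\alpha)=\mu$.

**The integrand.** For $\tau\in\mathbb S$ put
$$S(\tau)=\frac{k-2}3\tau_{11}\tau_{12}+\frac k6\tau_{11}^3,$$
$$d(\tau)=-\tau_{12}-\frac12\tau_{11}^2-(\tau_{22}-S(\tau))^2-\sum_{\max(i,j)\ge3}\tau_{ij}^2 .$$
At $0$, the function $1-e^{-d}$ has value $0$, gradient $-e_1\odot e_2$, and negative definite Hessian. Cut off its second order Taylor remainder in a sufficiently small ball. This gives $\rho\in C^\infty(\mathbb S)$ with $\rho=1-e^{-d}$ near $0$ and $-C\le\rho''\le-c<0$ everywhere.

The set $K=\{\rho>0\}$ is nonempty, bounded and convex, and $\rho'\ne0$ on $\partial K$. Its outer normal at $0\in\partial K$ points in the direction $e_1\odot e_2$.

Choose $\Psi\in C[0,\infty)\cap C^\infty(0,\infty)$ with $\Psi'>0$, $\Psi''\le0$, and $\Psi(t)=(-\log(1-t))^\alpha$ for small $t$. Put $G=-\Psi\circ\rho$ on $\overline K$. Then $G=-d^\alpha$ near $0$. In $K$ we have $G''=-\Psi'\rho''-\Psi''\rho'\otimes\rho'$, so
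$$c\rho^{\alpha-1}\le G''\le C\rho^{\alpha-2},\qquad c\rho^{\alpha-1}\le\langle G'\rangle\le C\rho^{\alpha-1}.\tag{7.1}$$

Define $f(z)=\max_{\tau\in\overline K}(\tau:z-G(\tau))$. Since $\Psi'(0+)=\infty$, the maximum is attained in $K$. Hence $G':K\to\mathbb S$ is a diffeomorphism with inverse $f'$, and $f''(G'(\tau))=G''(\tau)^{-1}$. Now (7.1) gives (1.2). Moreover $f^\infty(z)=\max_{\overline K}\tau:z$, so $f^\infty(e_1\odot e_2)=0$.

For $\tau_0\in K$, the integrand $f(z)-\tau_0:z$ satisfies (1.1) as well. By the Gauss–Green formula, subtracting this linear term changes (1.3) only by a constant. It therefore suffices to find a minimiser for $f$.

**The minimiser.** Near $x_1=0$, solve
$$A'=A^2+H,\qquad H'=-kAH,\qquad A(0)=0,\quad H(0)=1.$$
Then $A''=(2-k)AA'+kA^3$. Define a symmetric field by
$$\sigma_{11}=x_2A(x_1),\qquad\sigma_{12}=\sigma_{21}=-\tfrac12x_2^2A'(x_1),\qquad\sigma_{22}=\tfrac16x_2^3A''(x_1),$$
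with all other entries zero. Direct calculation gives $\operatorname{div}\sigma=0$, $\sigma_{22}=S(\sigma)$, and
$$d(\sigma)=\tfrac12x_2^2H,\qquad-d'(\sigma)=e_1\odot e_2+x_2A\,e_1\otimes e_1.$$
On a small cube $\Omega$ centred at $0$, the field $\sigma$ takes values in $\overline K$, in the region where $G=-d^\alpha$.

Set $u=we_1$, where
$$w=\operatorname{sgn}(x_2)\Big(1+\frac\alpha{2\alpha-1}\Big(\frac{H(x_1)}2\Big)^{\alpha-1}|x_2|^{2\alpha-1}\Big).$$
For $x_2\ne0$ we have $\partial_2w=\alpha\,d(\sigma)^{\alpha-1}$ and $\partial_1w=x_2A\,\partial_2w$. Since $\alpha>1/2$, it follows that $u\in BV\cap L^\infty$, with
$$\mathcal Eu=G'(\sigma),\qquad E^su=2\,e_1\odot e_2\ \mathcal H^{n-1}|_{\{x_2=0\}}.$$

Choose $u_0\in LD(\Omega)$ with the same trace as $u$. For every $v\in BD(\Omega)$, the formulas for $f$ and $f^\infty$ bound (1.3) from below by
$$\int_\Omega\sigma:dEv+\int_{\partial\Omega}\sigma:((u_0-v)\odot\mathbf n)\,d\mathcal H^{n-1}-\int_\Omega G(\sigma).$$
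Since $\operatorname{div}\sigma=0$, this quantity does not depend on $v$. Equality holds for $v=u$. Indeed, $\mathcal Eu=G'(\sigma)$ a.e., and on the jump set $\sigma=0$ and $f^\infty(e_1\odot e_2)=0$. Thus $u$ is a generalised minimiser with an interior jump. ∎
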